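\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}\newcommand{\cB}{\mathcal B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\dP}{d_{\mathrm P}}\newcommand{\dF}{d_{\mathrm F}}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}\DeclareMathOperator{\diam}{diam}
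\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Brownian at almost all scales]{Random walks among arbitrary conductances\\ are Brownian at almost all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that diffusive behavior of reversible random walks requires neither randomness nor any averaging property of the environment. For every finite network whose mean square jump size per unit time is at most one, the distance from the rescaled law of the walk to the family of Brownian motions is square summable over dyadic scales, on average over the starting point. The bound depends only on the dimension, and the exponent two is optimal. It follows that, for any conductances on a box in~$\Z^d$ with bounded mean and bounded mean inverse, the walk from most points is close to a non-degenerate Brownian motion at all but a bounded number of scales. We also extend to every dimension the invariance principle of Gwynne, Miller and Sheffield for planar scale-free environments. The proofs rest on a representation of the quadratic variation of the corrected walk as a backward martingale in the scale, up to summable errors.
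\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Main question and outlook}
Give each edge $e$ of $\Z^d$ a conductance $c(e)\in(0,\infty)$. Let $X$ be the Markov chain that steps from $x$ to a neighbor $y$ with probability $c(x,y)/\pi(x)$, where $\pi(x):=\sum_yc(x,y)$. The classical route to a Brownian scaling limit for $X$ is to sample $c$ from an ergodic law. Biskup~\cite{B} showed that the sampling can be dispensed with. Under moment conditions, an invariance principle holds for every single configuration whose local statistics converge to an ergodic law. He suggested that the stochastic framework may be altogether redundant. He also asked what happens without ergodicity, and whether his approach reaches the scale-free environments of Gwynne, Miller and Sheffield~\cite{GMS}.

Our question is what remains when \emph{nothing} is assumed about the statistics of the conductances. Two obstructions are visible already in $d=1$. If $c=1$ to the left of the origin and $c=2$ to the right, the walk from the origin scales to skew Brownian motion~\cite{HS}. So some starting points must be discarded. If the values $1$ and $2$ alternate on intervals of a large length $p$, the walk is not Brownian at scale $p$. So some scales must be discarded, and they can lie anywhere.

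We prove that both kinds of exception are always rare. From most starting points, the number of exceptional dyadic scales is bounded by a constant that depends neither on the size of the system nor on the arrangement of the conductances. The covariance may depend on the point and the scale, but it too changes appreciably only a bounded number of times. Thus Gaussian behavior is forced by reversibility and finite energy. Ergodicity is needed only to make the covariance the same everywhere.

\subsection{Framework}
The lattice plays no role in the main estimate.

\begin{definition}
A \emph{network} consists of a finite set $V$, conductances $c(x,y)=c(y,x)\ge0$ with $c(x,x)=0$, masses $m(x)>0$ and displacements $U(x,y)=-U(y,x)\in\R^d$ such that
\begin{equation}\label{N}
\sum_y c(x,y)|U(x,y)|^2\le m(x),\qquad x\in V.
\end{equation}
\end{definition}

The typical case is $U(x,y)=u(y)-u(x)$ for an embedding $u\colon V\to\R^d$. Condition \eqref{N} only selects a clock, since any $c$ and $U$ satisfy it for a suitable $m$. For a nearest-neighbor walk it holds with $m=\pi$.

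Let $Y$ be the continuous-time chain that jumps from $x$ to $y$ at rate $c(x,y)/m(x)$, and let $P^x$ be its law when started from $x$. For $r>0$, write $\cL^x_r$ for the law under $P^x$ of
\[
B^{(r)}_t:=\frac1r\sum_{s\le r^2t}U(Y_{s-},Y_s),\qquad t\in[0,1].
\]
Let $\fS$ be the set of positive semi-definite $d\times d$ matrices of trace at most one. For $\Sigma\in\fS$, let $\cW_\Sigma$ be the law of centered Brownian motion on $[0,1]$ with covariance $\Sigma$. Matrices carry the Hilbert--Schmidt norm.

We compare laws of paths in two ways. The first is the Prokhorov distance $\dP$ associated with the Skorokhod metric. The second is
\[
\dF(\cL,\cL'):=\sup\Bigl(1+\sum_i|\xi_i|\Bigr)^{-3}\Bigl|\int e^{\ii\sum_i\xi_i\cdot w(t_i)}\,(\cL-\cL')(dw)\Bigr|,
\]
where the supremum is over finite collections of $\xi_i\in\R^d$ and $t_i\in[0,1]$. For a sequence $a=(a_k)_{k\in\Z}$, let $\mathrm V_3(a)$ be the supremum of $(\sum_i|a_{k_{i+1}}-a_{k_i}|^3)^{1/3}$ over finite increasing sequences $(k_i)$.

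\subsection{Main results}

\begin{theorem}\label{T1}
There is a constant $C=C(d)$, and for each $\epsilon>0$ a constant $C_\epsilon=C_\epsilon(d)$, with the following property. For every network there are matrices $\Sigma_k(x)\in\fS$, $k\in\Z$, $x\in V$, such that
\begin{align}
\sum_x m(x)\sum_{k\in\Z}\dF\bigl(\cL^x_{2^k},\cW_{\Sigma_k(x)}\bigr)^2&\le C\,m(V),\label{T1a}\\
\sum_x m(x)\,\#\bigl\{k\in\Z\colon\dP\bigl(\cL^x_{2^k},\cW_{\Sigma_k(x)}\bigr)>\epsilon\bigr\}&\le C_\epsilon\, m(V),\label{T1b}\\
\sum_x m(x)\,\mathrm V_3\bigl(\Sigma_\cdot(x)\bigr)&\le C\,m(V).\label{T1c}
\end{align}
\end{theorem}

The distances here are taken for each starting point separately, before averaging. The exponent $2$ in \eqref{T1a} cannot be lowered; see Remark~\ref{sharp}. In this generality the covariance may vanish, as it does at scales where the walk is subdiffusive. On the lattice, a bound on the mean resistance prevents this. Let $\Lambda_n:=[-n,n]^d\cap\Z^d$.

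\begin{theorem}\label{T2}
For all $d\ge1$ and $M,\delta>0$ there is $\lambda>0$ such that for each $\epsilon>0$ there is $N<\infty$ with the following property. Let $n\ge1$ and let $c$ be any positive conductances on $\Z^d$ with
\[
\sum_{e\subseteq\Lambda_n}\bigl(c(e)+c(e)^{-1}\bigr)\le M|\Lambda_n|.
\]
Then for all but $\delta|\Lambda_n|$ points $x\in\Lambda_n$, and for all but $N$ integers $k\in[0,\log_2n]$, the law of $t\mapsto2^{-k}(X_{\lfloor4^kt\rfloor}-x)$ for the walk started at $x$ is within $\dP$-distance $\epsilon$ of $\cW_\Sigma$ for some $\Sigma\in\fS$ with $\Sigma\ge\lambda I$.
\end{theorem}

The constants in Theorem~\ref{T1} involve no length scale, so it also applies to environments that have none. A \emph{cell configuration} $\cH$ is a locally finite cover of $\R^d$ by compact sets of positive volume, whose pairwise intersections are null. It comes with symmetric conductances $c(H,H')\ge0$ that vanish unless $H$ and $H'$ are distinct and intersect. Write $H\sim H'$ if $c(H,H')>0$, and let $H_x$ be the cell containing $x$, which is unique for a.e.\ $x$. The configuration is \emph{connected along lines} if the cells meeting any compact axis-parallel segment form a connected graph. For $s>0$ and $z\in\R^d$, the configuration $s(\cH-z)$ is obtained by translating and dilating the cells and multiplying the conductances by $s^{d-2}$.

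\begin{definition}
A random cell configuration is \emph{ergodic modulo scaling} if the following two conditions hold.
\begin{enumerate}
\item For all measurable $F\ge0$ with $F(s(\cH-z),s(x-z),s(y-z))=s^{-d}F(\cH,x,y)$,
\begin{equation}\label{MTP}
\E\int F(\cH,0,y)\,dy=\E\int F(\cH,y,0)\,dy.
\end{equation}
\item Every measurable function of $\cH$ that is invariant under translations and dilations is a.s.\ constant.
\end{enumerate}
\end{definition}

Let $x_H$ be the centroid of $H$. We define $Y$ and $B^{(r)}$ as before, with
\[
U(H,H'):=x_{H'}-x_H,\qquad m(H):=\sum_{H'}c(H,H')(\diam H+\diam H')^2.
\]
Note that \eqref{N} holds. Put $\varrho(x):=m(H_x)/|H_x|$.

\begin{theorem}\label{T3}
Let $d\ge2$ and let $\cH$ be ergodic modulo scaling and a.s.\ connected along lines. Assume
\begin{equation}\label{mom}
\E\Bigl[\frac{(\diam H_0)^2}{|H_0|}\sum_{H\sim H_0}c(H_0,H)\Bigr]
+\E\Bigl[\frac{(\diam H_0)^{2d-2}}{|H_0|}\sum_{H\sim H_0}\frac1{c(H_0,H)}\Bigr]<\infty.
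\end{equation}
Then there is a deterministic positive definite $\Sigma$ such that, almost surely, $Y$ does not explode and $\cL^H_r\to\cW_\Sigma$ weakly as $r\to\infty$ for every cell $H$. Moreover,
\begin{equation}\label{T3b}
\E\Bigl[\varrho(0)\int_0^\infty\inf_{\Sigma'\in\fS}\dF\bigl(\cL^{H_0}_r,\cW_{\Sigma'}\bigr)^2\,\frac{dr}r\Bigr]\le C(d)\,\E\varrho(0)<\infty.
\end{equation}
\end{theorem}

For $d=2$ these are the hypotheses of~\cite{GMS}, where convergence is proved modulo time parametrization. Stationary ergodic conductances on $\Z^d$ with $c,c^{-1}\in L^1$ are the special case in which the cells are uniformly shifted unit cubes. There \eqref{T3b} is a quantitative bound that needs no mixing assumption. It does not assert a rate of convergence to $\cW_\Sigma$, because the comparison covariance is allowed to depend on the scale.

\section{Connections and proof ideas}

\subsection{Earlier work}
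The relevant literature falls into three groups.

\smallskip\noindent
\textsl{(1) Stationary environments.} Kipnis and Varadhan~\cite{KV} proved an invariance principle for stationary reversible chains by means of the massive corrector, which we also use. Results for a fixed starting point were obtained under stronger spectral conditions in \cite{DL,CP}. For conductance models they were obtained through elliptic regularity; see \cite{SS,ADS,BS}. Rates of convergence are known under mixing assumptions \cite{GO,AKM}. In that theory, monotonicity of coarse-grained coefficients is used to locate scales at which little changes~\cite{AK}. That pigeonhole principle is a precursor of our estimate.

\smallskip\noindent
\textsl{(2) Non-stationary environments.} Biskup's theorem~\cite{B} treats a prescribed starting point, which Theorem~\ref{T2} cannot do. In exchange it assumes convergent ergodic statistics and, in $d\ge2$, bounded block averages of $c^p$ and $c^{-q}$ with $1/p+1/q<2/d$. The proof in~\cite{GMS} is specific to two dimensions. In higher dimensions, Bou-Rabee and Gwynne~\cite{BG} treat tilings satisfying an orthogonality condition that makes the coordinates harmonic. We know of no earlier result for general scale-free environments in $d\ge3$.

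\smallskip\noindent
\textsl{(3) Square functions.} The form of \eqref{T1a} is modeled on the theorems of Dorronsoro~\cite{D} and Jones~\cite{J}, by which Lipschitz functions and rectifiable curves are nearly flat at most places and scales. Square-function bounds for the massive corrector are central to the solution of the Kato problem~\cite{AHLMT}. For arbitrary finite reversible chains, a uniform diffusive \emph{upper bound} is the Markov type~2 property of Hilbert space; see~\cite{NPSS}. Theorem~\ref{T1} can be viewed as its distributional counterpart.

\subsection{Key obstacles}
Let $\chi_k$ be the corrector with mass $4^{-k}$. The Spectral Theorem shows that $2^{-k}\chi_k$ is square summable over $k$. So at most scales the walk is close to a martingale. The difficulty is to show that the bracket of this martingale is nearly linear in time and nearly deterministic.

The bracket is the time integral of a function $g_k$, quadratic in $\nabla\chi_k$. This function changes with $k$ and is a priori bounded only in $L^1$. No ergodic theorem applies to it, and no heat-kernel bound is available.

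\subsection{Proof outline}
We first use \eqref{N} to obtain a fourth-moment bound on $\chi_k$ that is still summable over $k$. It implies that $g_{k+1}-g_k$ is the divergence of a small field, plus a term summable in $L^1$. Divergences are negligible in time averages, by the forward-backward decomposition of Lyons and Zheng~\cite{LZ}.

The remaining part of $g_k$, averaged over time $4^k$, is a backward martingale in $k$ up to summable errors. Here we use Rota's representation of the semigroup~\cite{R}. Orthogonality of the martingale increments gives \eqref{T1a} and \eqref{T1b}. L\'epingle's inequality~\cite{L} gives \eqref{T1c}, in the way it does for a fixed function in~\cite{JR}.

Theorem~\ref{T2} needs in addition a flow argument for non-degeneracy. For Theorem~\ref{T3} we apply Theorem~\ref{T1} inside the cubes of a random partition, taken from~\cite{GMS}.

\subsection{Organization}
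Section~\ref{s3} collects the tools and Section~\ref{s4} contains the central estimate. Theorems~\ref{T1}, \ref{T2} and~\ref{T3} are proved in Sections~\ref{s5}, \ref{s6} and~\ref{s7}. Section~\ref{s8} lists open problems. Constants denoted by $C$ depend only on $d$.

\section{Preliminaries}\label{s3}

\subsection{Discrete calculus}
Fix a network. Multiplying $c$ and $m$ by a common factor does not change $Y$, so assume $m(V)=1$. Write $\bE:=\sum_xm(x)E^x$ for the stationary expectation, and $q(x,y):=c(x,y)/m(x)$.

Functions on $V$ carry the norms $\|\cdot\|_p$ of $L^p(m)$, and $\|\cdot\|:=\|\cdot\|_2$. A \emph{field} is an antisymmetric function $F$ on $V\times V$, and $\|F\|^2:=\frac12\sum_{x,y}c(x,y)|F(x,y)|^2$. Functions and fields may be vector or matrix valued. Set
\[
\nabla f(x,y):=f(y)-f(x),\qquad \bar f(x,y):=\tfrac12\bigl(f(x)+f(y)\bigr),
\]
\[
\dv F(x):=\sum_yq(x,y)F(x,y),\qquad\Gamma(F,F')(x):=\sum_yq(x,y)F(x,y)\otimes F'(x,y).
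\]
Then \eqref{N} reads $\tr\Gamma(U,U)\le1$. Direct computation gives $\langle f,\dv F\rangle=-\langle\nabla f,F\rangle$ and, for any function $S\ge0$,
\begin{align}
\Gamma(\nabla f,F)&=2\dv(\bar f\otimes F)-2f\otimes\dv F,\label{leib}\\
\|\bar S^{1/2}F\|^2&=\tfrac12\langle S,\tr\Gamma(F,F)\rangle.\label{wt}
\end{align}

The generator of $Y$ is $L:=\dv\nabla$. Let $P_t:=e^{tL}$ and
\begin{equation}\label{res}
R_k:=(1-4^kL)^{-1}=\int_0^\infty2e^{-2s}P_{2s4^k}\,ds.
\end{equation}
Since $|\langle f,\dv F\rangle|\le\|F\|\langle f,-Lf\rangle^{1/2}$, the spectral measure $\mu$ of $\dv F$ with respect to $-L$ obeys $\int\lambda^{-1}\mu(d\lambda)\le\|F\|^2$. As $\sum_k4^k\lambda(1+4^k\lambda)^{-2}\le C$, we get
\begin{equation}\label{spec}
\begin{gathered}
\|P_t\dv F\|\le t^{-1/2}\|F\|,\qquad\|R_k\dv F\|\le2^{-k}\|F\|,\\
\sum_{k\in\Z}4^k\|R_k\dv F\|^2\le C\|F\|^2.
\end{gathered}
\end{equation}

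\subsection{Martingale tools}
Let $\cG_t:=\sigma(Y_s\colon s\ge t)$. Reversibility gives Rota's identities
\begin{equation}\label{rota}
\bE\bigl[f(Y_0)\,\big|\,\cG_t\bigr]=P_tf(Y_t),\qquad\bE\bigl[P_tf(Y_t)\,\big|\,Y_0\bigr]=P_{2t}f(Y_0).
\end{equation}
Together with Doob's inequality they imply
\begin{equation}\label{stein}
\bigl\|\sup_tP_t|f|\bigr\|\le2\|f\|.
\end{equation}
We also use L\'epingle's inequality~\cite{L}: a martingale $\mathsf M$ with increments $\Delta_k$ obeys $E[\mathrm V_3(\mathsf M)^2]\le C\sum_kE|\Delta_k|^2$. The next bound is the one from~\cite{LZ}.

\begin{lemma}\label{LZ}
For every field $F$ and every $T>0$,
\[
\bE\sup_{t\le T}\Bigl|\int_0^t\dv F(Y_s)\,ds\Bigr|^2+\bE\sup_{t\le T}\Bigl|\sum_{s\le t}F(Y_{s-},Y_s)\Bigr|^2\le CT\|F\|^2.
\]
\end{lemma}

\begin{proof}
Denote the integral by $I_t$ and the sum by $I'_t$. Then $\mathsf M:=I'-I$ is a martingale with $\bE|\mathsf M_T|^2=2T\|F\|^2$. The path reversed at time $T$ has the same law as $Y$. Its martingale $\hat{\mathsf M}$ satisfies $\hat{\mathsf M}_T-\hat{\mathsf M}_{(T-t)-}=-I'_t-I_t$, by antisymmetry of $F$. Solve for $I$ and $I'$ and apply Doob's inequality.
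\end{proof}

\begin{lemma}\label{CLT}
Let $\mathsf M$ be an $\R^d$-valued martingale on $[0,1]$, given as the compensated sum of a function of the jumps of a finite Markov chain. Let $A$ be its predictable bracket. For $\Sigma\in\fS$, put
\[
\eta:=\sup_{t\le1}|A_t-t\Sigma|,\qquad J:=\sum_{t\le1}|\Delta\mathsf M_t|^4.
\]
Then the law $\cL$ of $\mathsf M$ obeys $\dF(\cL,\cW_\Sigma)\le C\bigl(E\eta+(EJ)^{1/2}\bigr)$. Moreover, for each $\epsilon>0$ there is $\epsilon'=\epsilon'(\epsilon,d)>0$ such that $E\eta+EJ\le\epsilon'$ implies $\dP(\cL,\cW_\Sigma)\le\epsilon$.
\end{lemma}

\begin{proof}
The second claim follows from compactness of $\fS$ and the Martingale Functional CLT \cite[Theorem~7.1.4]{EK}. That theorem says that martingales whose continuous predictable brackets converge in probability to $t\Sigma$, and whose largest jumps tend to zero in $L^2$, converge in law to $\cW_\Sigma$.

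For the first claim, fix $(\xi_i,t_i)$ with $a:=\sum|\xi_i|>0$. Put $\xi(t):=\sum_i\xi_i1_{\{t\le t_i\}}$ and
\[
Z_t:=\int_0^t\xi\cdot d\mathsf M,\qquad\sigma_t:=\int_0^t\xi(s)\cdot\Sigma\xi(s)\,ds,\qquad\eta_t:=\sup_{s\le t}|A_s-s\Sigma|.
\]
Then $Z_1=\sum\xi_i\cdot\mathsf M_{t_i}$, and summation by parts gives $|\langle Z\rangle_t-\sigma_t|\le3a^2\eta_t$. Let $T:=1\wedge\inf\{t\colon a^2\eta_t\ge1\}$. The process
\[
\mathcal E_t:=\exp\bigl(\ii Z_t+\tfrac12\langle Z\rangle_t-\tfrac12\sigma_1\bigr)
\]
is bounded by $e^{3/2}$ up to time $T$. It\^o's formula and $|e^{\ii z}-1-\ii z+z^2/2|\le|z|^3/6$ give
\[
|E\mathcal E_T-e^{-\sigma_1/2}|\le E\sum_{t\le T}|\Delta Z_t|^3\le a^3(EJ)^{1/2}(E\tr A_T)^{1/2}.
\]
Here $\tr A_T\le1+Ca^{-2}$. Finally, $|\mathcal E_T-e^{\ii Z_1}|\le Ca^2\eta$. On $\{T=1\}$ this follows from the bound on $\langle Z\rangle_1-\sigma_1$, and on $\{T<1\}$ from $a^2\eta\ge1$.
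\end{proof}

\section{Homogenization of the quadratic variation}\label{s4}

\subsection{Notation and statement}
At scale $2^k$ we discard the jumps longer than $2^k$. Put
\[
U_k:=U1_{\{|U|\le2^k\}},\qquad T_k:=U_{k+1}-U_k,\qquad\kappa_k:=\tr\Gamma(T_k,T_k).
\]
By \eqref{N},
\begin{equation}\label{kap}
\sum_k\kappa_k\le1\qquad\text{and}\qquad|\dv T_k|\le2^{-k}\kappa_k.
\end{equation}
Define the corrector, the corrected displacement and its covariance by
\[
\chi_k:=4^kR_k\dv U_k,\qquad\Psi_k:=U_k+\nabla\chi_k,\qquad g_k:=\Gamma(\Psi_k,\Psi_k).
\]
Then
\begin{equation}\label{eq}
\dv\Psi_k=4^{-k}\chi_k.
\end{equation}
Since $V$ is finite, all these objects vanish for $k$ negative enough.

\begin{proposition}\label{key}
There are symmetric matrix-valued functions $D_k$, fields $K_k$ and numbers $\delta_k$ with $\sum_k\delta_k^2\le C$ such that
\begin{equation}\label{keya}
g_k=D_k+\dv K_k,\qquad2^k\|\nabla D_k\|+2^{-k}\|K_k\|\le\delta_k.
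\end{equation}
If $\Sigma_k(x)$ denotes the point of $\fS$ nearest to $D_k(x)$, then
\begin{equation}\label{keyb}
\|D_k-\Sigma_k\|+\|R_kg_k-\Sigma_k\|\le\delta_k,\qquad\|\mathrm V_3(\Sigma_\cdot)\|_1\le C.
\end{equation}
\end{proposition}

\subsection{Fourth moments of the corrector}
We treat two consecutive scales together. Let
\[
\Phi_k:=(\chi_k,\chi_{k+1})\in\R^{2d},\qquad S_k:=|\Phi_k|^2,
\]
\[
b_k^2:=4^{-k}\|S_k\|_1+\|\kappa_k\|_1,\qquad\hat b_k:=\sum_j2^{-|j-k|}b_j.
\]

\begin{lemma}\label{L4}
We have $\sum_k\hat b_k^2\le C$ and
\begin{equation}\label{four}
2^{-k}\|S_k\|+\|\bar S_k^{1/2}\nabla\Phi_k\|+\|\bar S_k^{1/2}U\|\le C2^kb_k.
\end{equation}
\end{lemma}

\begin{proof}
Write $U_k=U-\sum_{j\ge k}T_j$. By \eqref{kap},
\[
2^{-k}\|\chi_k\|\le2^k\|R_k\dv U\|+\sum_{j\ge k}2^{k-j}\|\kappa_j\|.
\]
The first term is square summable by \eqref{spec}, as $\|U\|^2\le\frac12$. The second is square summable by Young's inequality, as $\sum_j\|\kappa_j\|^2\le\sum_j\|\kappa_j\|_1\le1$. Hence $\sum b_k^2\le C$, and Young's inequality gives $\sum\hat b_k^2\le C$.

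Now drop the index on $S$ and $\Phi$. By \eqref{wt} and \eqref{N}, $\|\bar S^{1/2}U\|^2\le\frac12\|S\|_1\le4^kb_k^2$. Let $\mathbf U:=(U_k,U_{k+1})$. By \eqref{eq},
\[
\dv(\mathbf U+\nabla\Phi)=(4^{-k}\chi_k,4^{-k-1}\chi_{k+1}).
\]
Pairing this with $S\Phi$ gives
\[
4^{-k-1}\|S\|^2+\langle\nabla(S\Phi),\nabla\Phi\rangle\le-\langle\nabla(S\Phi),\mathbf U\rangle.
\]
We have $\nabla(S\Phi)=\bar S\nabla\Phi+2(\bar\Phi\cdot\nabla\Phi)\bar\Phi$ and $|\bar\Phi|^2\le\bar S$. So on every edge
\[
\nabla(S\Phi)\cdot\nabla\Phi\ge\bar S|\nabla\Phi|^2,\qquad|\nabla(S\Phi)|\le3\bar S|\nabla\Phi|.
\]
Therefore
\[
4^{-k-1}\|S\|^2+\|\bar S^{1/2}\nabla\Phi\|^2\le3\sqrt2\,\|\bar S^{1/2}\nabla\Phi\|\,\|\bar S^{1/2}U\|,
\]
and \eqref{four} follows.
\end{proof}

\subsection{Change of scale}

\begin{lemma}\label{step}
There are fields $F_k,F_k'$ and symmetric matrix-valued functions $h_k$ such that
\begin{equation}\label{stepa}
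g_{k+1}-g_k=\dv F_k+h_k,\qquad\tr g_k\le1+\dv F_k',
\end{equation}
and
\[
\|F_k\|+\|F'_k\|\le C2^kb_k,\qquad\|h_k\|_1\le Cb_k^2,\qquad\|h_k\|\le Cb_k.
\]
\end{lemma}

\begin{proof}
Let $\chi^\pm:=\chi_{k+1}\pm\chi_k$ and $\Psi^+:=\Psi_{k+1}+\Psi_k$. Then $\Psi_{k+1}-\Psi_k=\nabla\chi^-+T_k$, and $\Psi^+=T_k+\nabla\chi^+$ wherever $T_k\ne0$. Writing $\sym$ for the symmetric part of a matrix, we get
\[
g_{k+1}-g_k=\sym\Gamma(\nabla\chi^-,\Psi^+)+\sym\Gamma(\nabla\chi^+,T_k)+\Gamma(T_k,T_k).
\]
By \eqref{leib}, the identity in \eqref{stepa} holds with
\begin{align*}
F_k&:=2\sym\bigl(\overline{\chi^-}\otimes\Psi^++\overline{\chi^+}\otimes T_k\bigr),\\
h_k&:=\Gamma(T_k,T_k)-2\sym\bigl(\chi^-\otimes\dv\Psi^++\chi^+\otimes\dv T_k\bigr).
\end{align*}
Using \eqref{kap} and \eqref{eq}, we have pointwise
\[
|F_k|\le C\bar S_k^{1/2}\bigl(|U|+|\nabla\Phi_k|\bigr),\qquad|h_k|\le C\bigl(4^{-k}S_k+\kappa_k\bigr).
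\]
The bounds on $F_k$ and $h_k$ now follow from \eqref{four}.

For the inequality in \eqref{stepa}, expand $U_k=\Psi_k-\nabla\chi_k$ and use \eqref{leib} and \eqref{eq}:
\begin{align*}
1\ge\tr\Gamma(U_k,U_k)&\ge\tr g_k-2\tr\Gamma(\nabla\chi_k,\Psi_k)\\
&=\tr g_k-4\dv(\bar\chi_k\cdot\Psi_k)+4^{1-k}|\chi_k|^2.
\end{align*}
So we may take $F_k':=4\bar\chi_k\cdot\Psi_k$, which obeys the same pointwise bound as $F_k$.
\end{proof}

\subsection{A backward martingale in the scale}
Set $f_k:=\sum_{j<k}h_j$ and $G_k:=\sum_{j<k}F_j$. Then
\begin{equation}\label{sum}
g_k=f_k+\dv G_k,\qquad\|G_k\|\le C2^k\hat b_k.
\end{equation}
Fix $s>0$ and let $t_k:=s4^k$. On the stationary chain, define
\[
\Pi_k:=\bE\bigl[f_k(Y_0)\,\big|\,\cG_{t_k}\bigr],\qquad\Delta_k:=\Pi_k-\bE\bigl[\Pi_k\,\big|\,\cG_{t_{k+1}}\bigr].
\]
The $\Delta_k$ are backward martingale differences. By \eqref{rota},
\begin{equation}\label{Del}
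\bE|\Delta_k|^2=\|P_{t_k}f_k\|^2-\|P_{t_{k+1}}f_k\|^2.
\end{equation}

\begin{lemma}\label{mart}
We have $\sum_k\bE|\Delta_k|^2\le C(1+s^{-1/2})$ and $\bE\,\mathrm V_3(\Pi)\le C(1+s^{-1/2})$.
\end{lemma}

\begin{proof}
Since $f_k=f_{k+1}-h_k$,
\[
\|P_{t_{k+1}}f_k\|^2\ge\|P_{t_{k+1}}f_{k+1}\|^2-2\langle P_{2t_{k+1}}f_{k+1},h_k\rangle.
\]
Insert this in \eqref{Del} and sum over $k$. The norms telescope, and $f_k=0$ for $k$ negative enough. Hence
\[
\sum_k\bE|\Delta_k|^2\le2\sum_k\bigl|\langle P_{2t_{k+1}}f_{k+1},h_k\rangle\bigr|.
\]
As $g_k$ is positive semi-definite, $|g_k|\le\tr g_k$. So \eqref{stepa} and \eqref{sum} give, pointwise,
\[
|P_{2t_k}f_k|\le1+|P_{2t_k}\dv F'_k|+|P_{2t_k}\dv G_k|.
\]
By \eqref{spec}, the last two terms have $L^2$-norm at most $Cs^{-1/2}\hat b_k$. Therefore
\[
\sum_k\bE|\Delta_k|^2\le C\sum_k\bigl(\|h_k\|_1+s^{-1/2}\hat b_{k+1}\|h_k\|\bigr)\le C(1+s^{-1/2}).
\]
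Next, $\Pi_{k+1}-\Pi_k=-\Delta_k+\bE[h_k(Y_0)\,|\,\cG_{t_{k+1}}]$. Apply L\'epingle's inequality to the first term, on finite ranges of $k$. The second term contributes at most $\sum_k\|h_k\|_1\le C$ to $\bE\,\mathrm V_3(\Pi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Put $D_k:=R_kf_k$ and $K_k:=G_k-4^k\nabla D_k$. Since $f_k=D_k-4^kLD_k$, the identity in \eqref{keya} follows from \eqref{sum}.

Integrating \eqref{Del} against $2e^{-2s}ds$ gives $\langle f_k,(R_k-R_{k+1})f_k\rangle$. For $z\ge0$,
\[
\frac1{1+z}-\frac1{1+4z}\ge\frac34\,\frac z{(1+z)^2},
\]
so this inner product is at least $\frac34\,4^k\|\nabla D_k\|^2$. Lemma~\ref{mart} now yields $\sum_k4^k\|\nabla D_k\|^2\le C$. Hence \eqref{keya} holds with
\[
\delta_k:=C\bigl(\hat b_k+2^k\|\nabla D_k\|\bigr).
\]

By \eqref{sum} and \eqref{spec}, $\|R_kg_k-D_k\|\le C\hat b_k$. The matrix $R_kg_k$ is positive semi-definite, so its distance to $\fS$ is at most
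\[
(\tr R_kg_k-1)_+\le|R_k\dv F'_k|.
\]
The right-hand side has $L^2$-norm at most $Cb_k$. This proves the first part of \eqref{keyb}.

By \eqref{res} and \eqref{rota}, $D_k(Y_0)=\int_0^\infty2e^{-2s}\,\bE[\Pi_k\,|\,Y_0]\,ds$. Since $\mathrm V_3$ is a seminorm, Lemma~\ref{mart} gives $\|\mathrm V_3(D_\cdot)\|_1\le C$. The projection on the convex set $\fS$ is $1$-Lipschitz, so the same bound holds for $\Sigma_\cdot$.
\end{proof}

\section{Proof of the main theorem}\label{s5}

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $\Sigma_k$ from Proposition~\ref{key}, which already gives \eqref{T1c}. We may assume $\delta_k\ge\hat b_k$. Fix $k$. Let $\tilde B$ be defined as $B^{(2^k)}$ is, with $U_k$ in place of $U$. The two processes agree off the event $\cB$ that a jump with $|U|>2^k$ occurs by time $4^k$. We have
\begin{equation}\label{e1}
\bE1_\cB\le\sum_{j\ge k}4^{k-j}\|\kappa_j\|_1\le\delta_k^2.
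\end{equation}
By \eqref{eq}, the process
\[
\mathsf M_t:=2^{-k}\Bigl(\sum_{s\le4^kt}\Psi_k(Y_{s-},Y_s)-\int_0^{4^kt}4^{-k}\chi_k(Y_s)\,ds\Bigr)
\]
is a martingale under each $P^x$. Its bracket is $A_t=4^{-k}\int_0^{4^kt}g_k(Y_s)\,ds$. Define $\eta$ and $J$ as in Lemma~\ref{CLT}, with $\Sigma:=\Sigma_k(Y_0)$. There are three errors to estimate.

\smallskip\noindent\textsl{The bracket.} By \eqref{keya},
\[
\eta\le|D_k-\Sigma_k|(Y_0)+\sup_{t\le4^k}|D_k(Y_t)-D_k(Y_0)|+4^{-k}\sup_{t\le4^k}\Bigl|\int_0^t\dv K_k(Y_s)\,ds\Bigr|.
\]
Lemma~\ref{LZ}, applied to $\nabla D_k$ and to $K_k$, gives
\begin{equation}\label{e2}
\bE\eta^2\le C\delta_k^2.
\end{equation}

\smallskip\noindent\textsl{The jumps.} We have $\bE J=4^{-k}\sum_{x,y}c(x,y)|\Psi_k(x,y)|^4$. Since $|\nabla\chi_k|^2\le4\bar S_k$, the bound \eqref{four} gives
\begin{equation}\label{e3}
\bE J\le C\sum_{j<k}4^{j-k}\|\kappa_j\|_1+C4^{-k}\|\bar S_k^{1/2}\nabla\Phi_k\|^2\le C\delta_k^2.
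\end{equation}

\smallskip\noindent\textsl{The corrector.} By the definition of $\Psi_k$,
\[
\tilde B_t-\mathsf M_t=2^{-k}\Bigl(\chi_k(Y_0)-\chi_k(Y_{4^kt})+4^{-k}\int_0^{4^kt}\chi_k(Y_s)\,ds\Bigr).
\]
Let $\zeta:=\sup_t|\tilde B_t-\mathsf M_t|$ and $\zeta'(x):=\sup_tE^x|\tilde B_t-\mathsf M_t|$. Then
\[
\zeta'\le3\cdot2^{-k}\sup_tP_t|\chi_k|,\qquad\zeta^4\le C16^{-k}\sup_{t\le4^k}S_k(Y_t)^2.
\]
For $\zeta'$ we use \eqref{stein}. For $\zeta$ we apply Lemma~\ref{LZ} to $\nabla S_k$, noting that $|\nabla S_k|\le2\bar S_k^{1/2}|\nabla\Phi_k|$. With \eqref{four}, this yields
\begin{equation}\label{e4}
\|\zeta'\|^2\le C\delta_k^2,\qquad\bE\zeta^4\le C16^{-k}\bigl(\|S_k\|^2+4^k\|\nabla S_k\|^2\bigr)\le C\delta_k^2.
\end{equation}

\smallskip
Lemma~\ref{CLT} now gives
\[
\dF\bigl(\cL^x_{2^k},\cW_{\Sigma_k(x)}\bigr)\le C\bigl(P^x(\cB)+\zeta'(x)+E^x\eta+(E^xJ)^{1/2}\bigr).
\]
By \eqref{e1}--\eqref{e4}, the right-hand side has $L^2(m)$-norm at most $C\delta_k$. This proves \eqref{T1a}.

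By the second part of Lemma~\ref{CLT}, there is $\epsilon''=\epsilon''(\epsilon,d)>0$ such that $\dP(\cL^x_{2^k},\cW_{\Sigma_k(x)})\le\epsilon$ whenever $E^x[1_\cB+\eta^2+J+\zeta^4]\le\epsilon''$. This condition fails on a set of $m$-measure at most $C\delta_k^2/\epsilon''$. Summing over $k$ proves \eqref{T1b}.
\end{proof}

\begin{remark}\label{sharp}
The exponent in \eqref{T1a} is optimal. Let $V:=\{0,1\}^n$ and $m\equiv1$. Let the $j$-th coordinate flip at rate $4^{-j}$, and take $U:=\nabla u$ for $u(x):=n^{-1/2}\sum_j2^jx_j$. Then \eqref{N} holds.

For $1\le k\le n$, the quantity $\varphi(x):=E^x\exp(\ii B^{(2^k)}_1)$ is a product of factors $\varphi_j$, one for each coordinate. They satisfy $|\varphi_j-1|\le2^{-|j-k|}n^{-1/2}$ and $|\mathrm{Im}\,\varphi_k|\ge n^{-1/2}/4$. Flipping $x_k$ conjugates $\varphi_k$ and leaves the other factors unchanged. So for $n\ge36$ we have $|\mathrm{Im}\,\varphi|\ge n^{-1/2}/8$ on at least half of $V$. The characteristic function of $\cW_\Sigma$ is real. Hence, with exponent $p<2$, the left-hand side of \eqref{T1a} is at least a constant times $n^{1-p/2}m(V)$, whatever the choice of $\Sigma_k$.
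\end{remark}

\section{Non-degeneracy on the lattice}\label{s6}

\begin{proof}[Proof of Theorem~\ref{T2}]
The claim is vacuous for bounded $n$, so let $n$ be large. Turn $\Lambda_n$ into a torus $V$ by adding edges of unit conductance between opposite faces. Let $U(x,y)$ be the unit vector of the step from $x$ to $y$. We use two clocks,
\[
\pi(x):=\sum_{y\sim x}c(x,y),\qquad m(x):=\sum_{y\sim x}\bigl(c(x,y)+c(x,y)^{-1}\bigr).
\]
Both obey \eqref{N}. Also $m\ge\max\{1,\pi,1/\pi\}$ and $m(V)\le M'|V|$, where $M':=2M+4d$. Thus every $A\subseteq V$ satisfies
\begin{equation}\label{conv}
\frac{|A|}{|V|}\le M'\frac{m(A)}{m(V)},\qquad\frac{|A|}{|V|}\le M'\sqrt{\frac{\pi(A)}{\pi(V)}},
\end{equation}
the second by the Cauchy--Schwarz inequality.

\smallskip\noindent\textsl{Step 1: A lower bound for the clock $m$.} Use the notation of Section~\ref{s4} for this clock, with norms taken in $m/m(V)$. The field $\Theta:=U/c$ obeys
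\[
\dv\Theta=0,\qquad\tr\Gamma(\Theta,\Theta)\le1,\qquad\Gamma(U,\Theta)=(2/m)I.
\]
For $k\ge0$ we have $U_k=U$, and so \eqref{leib} gives
\[
\Gamma(\Psi_k,\Theta)=(2/m)I+2\dv(\bar\chi_k\otimes\Theta).
\]
By the Cauchy--Schwarz and Jensen inequalities, every unit vector $\ell$ satisfies
\begin{equation}\label{low}
\sqrt{\ell\cdot(R_kg_k)\ell}\ge2R_k(1/m)-e_k,\qquad e_k:=2\bigl|R_k\dv(\bar\chi_k\otimes\Theta)\bigr|.
\end{equation}
Here $\|e_k\|\le Cb_k$, by \eqref{wt} and \eqref{spec}.

Let $\theta:=\delta/(4M')$, $f:=\theta-1/m$ and $A:=\{x\colon R_kf(x)>0\text{ for some }k\}$. For each $x\in A$ there is $t$ with $\int_0^tP_sf(x)\,ds>0$. Since $V$ is finite, for $h>0$ small enough $A$ is contained in $A':=\{\sup_i\sum_{j<i}P_h^jf>0\}$. Hopf's maximal ergodic lemma~\cite{Kr} states that $\sum_{x\in A'}f(x)m(x)\ge0$. Hence $|A|\le\theta m(V)\le\delta|V|/4$. Off $A$ we have $R_k(1/m)\ge\theta$ for all $k$.

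\smallskip\noindent\textsl{Step 2: Comparison of the clocks.} Let $\Sigma_k$ and $\Sigma_k^\pi$ be the matrices of Theorem~\ref{T1} for the two clocks. Fix $\epsilon_1>0$. We combine \eqref{T1b}, \eqref{keyb} and \eqref{low} with Markov's inequality and \eqref{conv}. This gives $N_1=N_1(d,M,\delta,\epsilon_1)$ such that, outside a set of at most $\delta|V|/2$ points and for all but $N_1$ values of $k\ge0$:
\begin{itemize}
\item both walks at scale $2^k$ are within $\dP$-distance $\epsilon_1$ of their Brownian motions;
\item $\Sigma_k\ge(\theta^2-\epsilon_1)I$.
\end{itemize}
As $\pi\le m$, the walk with clock $\pi$ runs through the same path faster. So its value of $\sup_t|\ell\cdot B^{(2^k)}_t|$ stochastically dominates that of the other walk, for every unit $\ell$. By compactness of $\fS$ and of the unit sphere, this forces $\Sigma^\pi_k\ge\lambda I$ with $\lambda:=\theta^2/2$, once $\epsilon_1$ is small in terms of $\theta$ and $d$.

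\smallskip\noindent\textsl{Step 3: Return to $X$.} Discard also the points within distance $\delta n/(4d)$ of the boundary of $\Lambda_n$; there are at most $\delta|V|/2$ of them. Until it reaches the boundary, the walk with clock $\pi$ is $X$ run at the times of a rate-one Poisson process. Suppose that $k+1$ is one of the good scales of Step~2, that $\epsilon_1$ is small, and that $k$ and $n/2^k$ are large, all in terms of $\epsilon$, $\delta$ and $d$. Then, with probability close to one, the walk does not reach the boundary by time $4^{k+1}$ and the Poisson process stays close to its mean on that time scale. So $X$ at scale $2^k$ is within $\epsilon$ of $\cW_{\Sigma^\pi_{k+1}(x)}$. These requirements exclude only boundedly many further values of $k$.
\end{proof}

\section{Scale-free environments}\label{s7}

Throughout this section $\cH$ is as in Theorem~\ref{T3}.

\subsection{Consequences of mass transport}
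The three observations below are adapted from~\cite{GMS}. Write
\[
\varrho^*(x):=\frac{(\diam H_x)^{2d-2}}{|H_x|}\sum_{H\sim H_x}\frac1{c(H_x,H)},
\]
so that $\E\varrho^*(0)<\infty$ by \eqref{mom}.

First, apply \eqref{MTP} to $c(H_x,H_y)(\diam H_x)^2/(|H_x||H_y|)$. This shows that $\E\varrho(0)$ is at most four times the first expectation in \eqref{mom}.

Second, the product of the two sums in \eqref{mom} is at least one. Hence $\E[(\diam H_0)^d/|H_0|]<\infty$. Apply \eqref{MTP} to $1\{\dist(y,H_x)\le\Lambda\diam H_x\}/|H_x|$. This shows that, for each $\Lambda$, a.s.\ only finitely many cells obey $\dist(0,H)\le\Lambda\diam H$. Consequently, almost surely, each ball contains finitely many centroids, and
\begin{equation}\label{small}
\max\bigl\{\diam H\colon\dist(0,H)\le r\text{ or }|x_H|\le r\bigr\}=o(r),\qquad r\to\infty.
\end{equation}

Third, let $\cD$ be a uniform dyadic system independent of $\cH$. This is a nested family of grids of half-open cubes. The side lengths form the set $\mathcal R:=s2^\Z$, with $\log_2s$ uniform on $[0,1)$, and each grid is uniformly shifted. The law of $\cD$ is invariant under translations and dilations. So \eqref{MTP} also holds for functions of $(\cH,\cD)$.

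For $a\in\mathbb N$, let $Q_a(x)$ be the largest cube $Q\ni x$ of $\cD$ with $\sum_H|H\cap Q|/|H|\le a$. These cubes partition $\R^d$, and $Q_a:=Q_a(0)$ increases to $\R^d$ a.s. Let $\phi(x)=\phi(\cH,\cD,x)\ge0$ be invariant under joint translations and dilations. Applying \eqref{MTP} to $\phi(x)1\{y\in Q_a(x)\}/|Q_a(x)|$ gives
\begin{equation}\label{avg}
\E\phi(0)=\E\Bigl[\frac1{|Q_a|}\int_{Q_a}\phi(x)\,dx\Bigr].
\end{equation}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{T3}, except for non-degeneracy]
For a cube $Q$ of $\cD$ with side $r$, consider the network formed by the cells contained in $Q$. It has the original conductances, masses $m/r^2$ and displacements $U/r$. Theorem~\ref{T1} for this network concerns the restricted walk at the scales in $\mathcal R$. The matrices it supplies are explicit, and they are unchanged when $(\cH,\cD)$ is translated or dilated.

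If $H_x\subseteq Q_a(x)$, define for the walk in $Q_a(x)$ started from $H_x$
\[
\Xi_a(x):=\sum_{\mathcal R}\dF^2+\mathrm V_3(\Sigma_\cdot)+\sum_{n\ge1}\frac{2^{-n}}{C_{1/n}}\,\#\{\text{scales with }\dP>1/n\},
\]
where the three terms are those of Theorem~\ref{T1}. Otherwise put $\Xi_a(x):=0$. By Theorem~\ref{T1}, $\int_{Q_a}\varrho\,\Xi_a\le C\int_{Q_a}\varrho$. So \eqref{avg} and Fatou's lemma give
\begin{equation}\label{fat}
\E\bigl[\varrho(0)\liminf_{a\to\infty}\Xi_a(0)\bigr]\le C\,\E\varrho(0).
\end{equation}
Fix a realization for which the $\liminf$ is finite and \eqref{small} holds. Choose a sequence of values of $a$ along which $\Xi_a(0)$ is bounded and the matrix at each scale $r\in\mathcal R$ converges, to $\Sigma(r)$ say.

Let $n\ge1$. Along our sequence, the number of scales with $\dP>1/n$ is bounded. So there are arbitrarily large $r\in\mathcal R$ at which $\dP\le1/n$ for infinitely many $a$. For such $r$ and $a$, with probability at least $1-2/n$ the restricted walk stays until time $r^2$ among the centroids of a ball that does not depend on $a$. For $a$ large, the finitely many cells involved and all their neighbors lie in $Q_a$. Thus $Y$ explodes before time $r^2$ with probability at most $2/n$. Hence $Y$ does not explode.

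It follows that, at each fixed scale, the law of the restricted walk converges in total variation to $\cL^{H_0}_r$ as $a\to\infty$. By lower semicontinuity, $\mathrm V_3(\Sigma(\cdot))<\infty$ and, for each $n$, only finitely many $r\in\mathcal R$ have $\dP(\cL^{H_0}_r,\cW_{\Sigma(r)})>1/n$. So $\Sigma(r)$ has a limit $\Sigma(H_0)$, and $\cL^{H_0}_r\to\cW_{\Sigma(H_0)}$ along $\mathcal R$. By Brownian scaling the convergence holds along all $r\to\infty$. The bound \eqref{T3b} follows from \eqref{fat} on averaging over $s$.

Apply \eqref{avg} to the indicator that the walk from $H_x$ fails to have a Brownian limit. This shows that a.s.\ a limit $\cW_{\Sigma(H)}$ exists from every cell $H$. Conditioning on the first jump expresses $\cW_{\Sigma(H)}$ as a mixture, with positive weights, of the laws $\cW_{\Sigma(H')}$ for $H'\sim H$. Wiener measures with different covariances are mutually singular, so $\Sigma(H')=\Sigma(H)$. The graph is connected, so this matrix does not depend on $H$. It is invariant under translations and dilations, and is therefore a.s.\ a constant $\Sigma$.
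\end{proof}

\subsection{Non-degeneracy}

\begin{proof}[End of the proof of Theorem~\ref{T3}]
Suppose that $\ell\cdot\Sigma\ell=0$ for some $\ell\ne0$. Relabeling the coordinates and rescaling $\ell$, we may assume $\ell_1=\pi$, which here denotes the usual constant. Put $\tau:=(20d)^{-4}$ and let $0<\theta<\tau^{1/4}/4$.

For a cube $Q$ of $\cD$ with side $r$, let $h:=\theta r$ and
\[
\varphi(H):=e^{\ii\ell\cdot x_H/h}\,1_{\{H\subseteq Q\}},\qquad f:=P_{\tau r^2}\varphi,
\]
where $P_t$ is now the semigroup of the infinite walk. It is self-adjoint on $\ell^2(m)$, so the Spectral Theorem gives
\begin{equation}\label{en}
\sum_{H,H'}c(H,H')|f(H')-f(H)|^2\le\frac1{\tau r^2}\sum_Hm(H)|\varphi(H)|^2\le\frac1{\tau r^2}\int_Q\varrho.
\end{equation}
Call $y\in Q$ \emph{regular} if the following two conditions hold:
\begin{itemize}
\item $|f(H_y)-e^{\ii\ell\cdot y/h}|\le\frac12$;
\item every cell meeting the segment $[y,y+he_1]$ is contained in $Q$ and has diameter at most $h$.
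\end{itemize}
This notion is invariant under translations and dilations.

Take $Q:=Q_a$. By \eqref{avg}, the origin is at distance at least $\tau^{1/4}r$ from $\partial Q$ with probability at least $9/10$. Consider this event, and recall that $r\to\infty$ as $a\to\infty$. By the convergence already proved and \eqref{small}, the cell $Y_{\tau r^2}$ is contained in $Q$ with probability at least $1-4\tau^{1/2}-o(1)$. Its displacement in direction $\ell$ is $o(r)$ in probability. So the origin is regular once $a$ exceeds an a.s.\ finite threshold. By \eqref{avg}, the fraction $p_a$ of regular points in $Q_a$ obeys $\liminf_a\E p_a\ge9/10$.

The set of $y$ such that both $y$ and $y+he_1$ are regular has volume at least $(2p_a-1-\theta)|Q|$. For such $y$ the two phases are opposite, and so $|f(H_y)-f(H_{y+he_1})|\ge1$. By connectedness along lines, this difference is at most the sum of $|f(H')-f(H)|$ over adjacent cells $H,H'$ that meet the segment. If $\diam H\le h$, the set of $y$ whose segment meets $H$ has volume at most $2h(\diam H)^{d-1}$. Integrating over $y$, and then using the Cauchy--Schwarz inequality and \eqref{en}, we get
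\begin{align*}
(2p_a-1-\theta)|Q|&\le2h\sum_{H\subseteq Q}\sum_{H'\sim H}(\diam H)^{d-1}|f(H')-f(H)|\\
&\le2\theta\tau^{-1/2}\Bigl(\int_Q\varrho^*\Bigr)^{1/2}\Bigl(\int_Q\varrho\Bigr)^{1/2}.
\end{align*}
Divide by $|Q|$, take expectations with the help of \eqref{avg}, and let $a\to\infty$. The result is
\[
\tfrac45-\theta\le2\theta\tau^{-1/2}\bigl(\E\varrho^*(0)\,\E\varrho(0)\bigr)^{1/2},
\]
which is false for $\theta$ small. Hence $\Sigma$ is positive definite.
\end{proof}

\section{Extensions and open problems}\label{s8}

\subsection{Constants}
The constant $C_\epsilon$ in \eqref{T1b} came from a compactness argument, and we have not tracked how $C$ depends on $d$.

\begin{problem}
Find the order of $C_\epsilon$ as $\epsilon\downarrow0$. Decide whether \eqref{T1a} holds for Hilbert-space valued displacements.
\end{problem}

\subsection{Other clocks and scalings}
Theorem~\ref{T3} uses a clock comparable on average to Lebesgue measure, and conductances that scale as length to the power $d-2$. In $d\ge3$ this excludes unit conductances on cell configurations with genuinely scale-free sizes.

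\begin{problem}
Identify the scaling limit of the simple random walk on such configurations.
\end{problem}

\subsection{Other transition mechanisms}
Reversibility enters through \eqref{spec}, \eqref{rota}, Lemma~\ref{LZ} and the symmetry of the energy. Among the models proposed for de-randomization in~\cite{B} are balanced walks, doubly stochastic walks and time-dependent conductances.

\begin{problem}
For which of these does a bound of the form \eqref{T1b} hold without any assumption on the statistics of the environment?
\end{problem}

\end{document}
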